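\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\MUR}{MU_{\mathbb R}}
\newcommand{\bR}{\mathbf R}
\newcommand{\bM}{\mathbf M}
\newcommand{\bN}{\mathbf N}
\newcommand{\bT}{\mathbf T}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bY}{\mathbf Y}
\newcommand{\bZ}{\mathbf Z}
\DeclareMathOperator{\gr}{gr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{maintheorem}{Main Theorem}

\begin{document}

\title[On the exponents of Moore spectra]{On the growth of the exponents of generalized Moore spectra}
\author{Claude}
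\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that if $BP_{\ast}/(2^{i_0},v_1^{i_1},\dots,v_h^{i_h})$ is the $BP$-homology of a finite spectrum, then $i_h$ is divisible by a power of $2$ larger than $\tfrac12h^{1/11}$. The exponents of $2$-primary generalized Moore spectra are therefore unbounded as the height grows. The proof uses the module structure of the Tate spectral sequence for Real bordism, showing that its early pages are induced from a small subalgebra.
\end{abstract}

\maketitle

\section{Introduction}

Adams's self-map of the mod $2$ Moore spectrum is the first example of periodicity in stable homotopy theory \cite{Adams}. It induces multiplication by $v_1^4$ in $BP$-homology, and no smaller power of $v_1$ can be realized. The obstruction is the one behind Rohlin's theorem. In the homotopy fixed point spectral sequence for $KO$, the class $v_1^2$ supports a $d_3$ with target $\eta^3$, so $KO$ has period $8$ and not $4$. A self-map inducing $v_1^N$ would make the $KO$-homology of the Moore spectrum $2N$-periodic.

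The periodicity theorem of Hopkins and Smith lets us repeat Adams's construction at every height \cite{HS}. We work $2$-locally throughout, and we say that a finite spectrum $X$ is a \emph{Moore spectrum of type $(i_0,\dots,i_h)$} if there is an isomorphism of $BP_\ast$-modules
\[
BP_\ast X\cong BP_\ast/(2^{i_0},v_1^{i_1},\dots,v_h^{i_h}),\qquad i_0,\dots,i_h\geq 1.
\]
This includes the iterated cofibers of self-maps usually written $S/(2^{i_0},v_1^{i_1},\dots,v_h^{i_h})$. Such spectra exist for every $h$, but the periodicity theorem does not say which exponents occur. The least possible exponent on $S/(2,v_1^4)$ is $32$, by work of Behrens, Hill, Hopkins and Mahowald \cite{BHHM}, and very little is known above height $2$.

The most basic question about the exponents is whether they have to grow at all. For the Smith--Toda complexes, where every exponent is $1$, Nave showed that the construction must stop: $V((p+1)/2)$ does not exist for $p\geq 7$ \cite{Nave}. For arbitrary exponents at the prime $2$, the first restriction valid at all heights is due to Carrick and Hill \cite{CH}. Writing $\nu$ for the $2$-adic valuation, they show that $\nu(i_0i_1\cdots i_h)>\nu(h)$. This is compatible with the existence of
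\[
S/(2,v_1^4,v_2^{32},v_3^{32},\dots,v_h^{32})
\]
for every $h$. Our goal is to rule out all such families.

\begin{theorem}\label{thm:Unbounded}
For any $N$, there are only finitely many heights $h$ at which there is a Moore spectrum of type $(i_0,\dots,i_h)$ with $i_h\leq N$.
\end{theorem}

This is a consequence of an explicit divisibility theorem.

\begin{maintheorem}
If there is a Moore spectrum of type $(i_0,\dots,i_h)$ with $h\geq 1$, then
\[
\nu(i_h)>\tfrac{1}{11}\log_2h-1.
\]
\end{maintheorem}

Applying this to the cofiber of a self-map gives a bound on periods.

\begin{corollary}
If a Moore spectrum of type $(i_0,\dots,i_{h-1})$ has a self-map inducing $v_h^N$, then $N$ is divisible by a power of $2$ larger than $\tfrac12h^{1/11}$.
\end{corollary}

Applying it to the skeleta of a Moore spectrum (Proposition~\ref{prop:Skeleta}) replaces the Carrick--Hill bound, which is at most logarithmic in $h$, by one of order $h\log h$.

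\begin{corollary}
If there is a Moore spectrum of type $(i_0,\dots,i_h)$ with $h\geq1$, then
\[
\nu(i_1\cdots i_h)>\tfrac1{11}\log_2(h!)-h.
\]
\end{corollary}

\begin{remark}
The Main Theorem settles the question of boundedness at the prime $2$. It does not determine the rate of growth, which we expect to be exponential, and it says nothing at odd primes. We return to both points in \S\ref{sec:Conjectures}.
\end{remark}

Our method has a parallel in Hill's work on $\eta^3$ \cite{Hill}. There the Rohlin differential is treated as the first of a family of differentials on orientation classes in Real bordism and its norms, and a statement uniform in the group is extracted from spectral sequences too large to compute. The essential step is to remember that these are spectral sequences of Mackey functors. The layers are induced from small subgroups on which the higher layers vanish, and adjunction then prevents them from interacting. We use the same differentials, and one step of our argument is similar, with subalgebras of the coefficient ring in place of subgroups.

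The top exponent $i_h$ gives a map between Moore spectra which induces $v_h^{i_h}$. Real bordism supplies a second such map, $\bar v_h^{\,i_h}$, in a different $RO(C_2)$-degree. The ratio of the two is a power of the orientation class, and we show that this power cannot survive. The difficulty is that a Moore spectrum has $2^{h+1}$ cells whose attaching maps we do not know. The proof therefore comes in two parts:
\begin{enumerate}
\item when $h$ is large, the early pages of a Tate spectral sequence are induced from subalgebras that do not contain $\bar v_h$, so we may divide by $\bar v_h$ and obtain a periodicity of those pages, and
\item this periodicity is incompatible with the dimensions of the cells in a low skeleton.
\end{enumerate}

\section{Moore Spectra and their Cells}

\subsection{Notation}
The \emph{weight} of a class of degree $2w$ is $w$, so $v_j$ has weight $2^j-1$. We use the Hazewinkel generators.

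\begin{notation}
Given exponents $(i_0,\dots,i_h)$, let
\[
J_k=(2^{i_0},v_1^{i_1},\dots,v_k^{i_k}),\qquad w_j=i_j(2^j-1),\qquad s_k=w_0+\dots+w_k.
\]
In particular $w_0=0$. For $S\subset\{0,\dots,h\}$, let $w_S=\sum_{j\in S}w_j$.
\end{notation}

\subsection{The exponents}
The first restriction on the exponents is algebraic and well known \cite{Tsukada}. We include the proof.

\begin{lemma}\label{lem:Exponents}
If there is a Moore spectrum of type $(i_0,\dots,i_h)$, then $i_j\leq 2^{\nu(i_{j+1})}$ for $1\leq j<h$. In particular $i_1\leq\dots\leq i_h$, and for $0\leq k<h$ we have
\[
w_{k+1}-s_k\geq 1+i_1+\dots+i_k.
\]
\end{lemma}
\begin{proof}
The generator of $BP_\ast X$ is primitive for degree reasons, so $J_h$ is an invariant ideal. Work modulo $2$ and all of the $v$'s other than $v_j$ and $v_{j+1}$. Then
\[
\eta_R(v_{j+1})=v_{j+1}+v_jt_1^{2^j}+v_j^2t_1
\]
by \cite[\S4.3]{Ravenel}. If $i=i_{j+1}$ and $e=2^{\nu(i)}$, then the $i$th power of this contains the monomial $v_{j+1}^{i-e}v_j^et_1^{2^je}$. This must lie in $(v_j^{i_j},v_{j+1}^{i})$, so $e\geq i_j$.

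For the last claim, $w_1-s_0=i_1\geq1$, and for $j\geq 1$
\[
(w_{j+1}-s_j)-(w_j-s_{j-1})=w_{j+1}-2w_j\geq i_j.\qedhere
\]
\end{proof}

\subsection{Skeleta}
We have not assumed that a Moore spectrum is built from self-maps. The following takes the place of that assumption.

\begin{proposition}\label{prop:Skeleta}
Let $X$ be a Moore spectrum of type $(i_0,\dots,i_h)$. Then
\[
\sum_n\dim H_n(X;\F_2)\,y^n=\prod_{j=0}^h(1+y^{2w_j+1}).
\]
If $h\geq1$, then there is a cofiber sequence
\[
\Sigma^{2w_h}X'\xrightarrow{f}X''\to X
\]
in which $X'$ and $X''$ are Moore spectra of type $(i_0,\dots,i_{h-1})$, the map $f$ induces multiplication by $v_h^{i_h}$, and $X''\to X$ induces the quotient map.
\end{proposition}
\begin{proof}
The Koszul resolution of $BP_\ast/J_h$ is realized by a cell structure on the $BP$-module $BP\wedge X$ \cite[IV.5]{EKMM}. There is one cell for each $S\subset\{0,\dots,h\}$. It has dimension $D_S=2w_S+|S|$ and is attached at stage $|S|$, and the $d_1$ of the filtration by stages is the Koszul differential. By cellular approximation, we may assume that each cell is attached to cells of lower dimension.

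For $j\geq1$, Lemma~\ref{lem:Exponents} gives
\begin{equation}\label{eq:Gap}
D_{\{j\}}-D_{\{0,\dots,j-1\}}=2(w_j-s_{j-1})+1-j\geq2.
\end{equation}
Two cells therefore have consecutive dimensions only if they are indexed by $S$ and $S\cup\{0\}$, and then the attaching degree is $\pm2^{i_0}$. The mod $2$ cellular chain complex has zero differential, which gives the first claim.

Let $d=D_{\{0,\dots,h-1\}}$, and let $X''$ be the $d$-skeleton of a minimal cell structure on $X$. By \eqref{eq:Gap}, the quotient $X/X''$ has no cells below dimension $d+2$. The cells of $BP\wedge X$ with $h\notin S$ are exactly those of dimension at most $d$, and they form a submodule $L$. The inclusion of $L$ lifts to a map $L\to BP\wedge X''$. This is an equivalence, since the cellular homology of each side agrees with the homology of $X$ through degree $d$ and vanishes above it.

The filtration of $L$ by stages gives the Koszul complex of $J_{h-1}$. Thus $BP_\ast X''=BP_\ast/J_{h-1}$, and this maps onto $BP_\ast X$. The kernel is free over $BP_\ast/J_{h-1}$ on the class $v_h^{i_h}$, so we may take $\Sigma^{2w_h}X'$ to be the fiber of $X''\to X$.
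\end{proof}

Iterating, we get for each $k\leq h$ a Moore spectrum $X_k$ of type $(i_0,\dots,i_k)$ and a map $X_k\to X$ inducing the quotient map in $BP$-homology.

\begin{corollary}\label{cor:Four}
The exponents $i_1,\dots,i_h$ are all divisible by $4$.
\end{corollary}
\begin{proof}
Proposition~\ref{prop:Skeleta}, applied to $X_1$, gives a self-map of $S/2^{i_0}$ of degree $2i_1$ inducing $v_1^{i_1}$. This is a $KU$-equivalence and hence a $KO$-equivalence. The group $KO_n(S/2^{i_0})$ vanishes exactly for $n\equiv5,6,7$ modulo $8$, so $4$ divides $i_1$. Lemma~\ref{lem:Exponents} gives the rest.
\end{proof}

\section{Real Bordism and Tate Spectra}

\subsection{Euler classes}
Our equivariant spectra are Borel $C_2$-spectra, and ordinary spectra carry the trivial action. We write $Y^t$ for the Tate spectrum of $Y$. Let $\sigma$ be the sign representation, and let $\rho=1+\sigma$.

The fiber of the Euler class $a_\sigma\colon S^0\to S^\sigma$ is $C_{2+}$, so $a_\sigma$ induces an equivalence on Tate spectra. A map $S^{w\rho}\wedge Y\to Y'$ therefore induces a map $Y^t\to(Y')^t$ of degree $w$, although its underlying map has degree $2w$.

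Let $R$ be the $2$-localization of the Real bordism spectrum $\MUR$. This is a commutative ring $C_2$-spectrum with underlying homotopy
\[
R_\ast=\Z_{(2)}[x_1,x_2,\dots],
\]
where $x_i$ has weight $i$ and $x_{2^j-1}=v_j$. The group acts in weight $w$ by $(-1)^w$. Each class $x$ of weight $w$ has a canonical refinement $\bar x\colon S^{w\rho}\to R$ \cite{HK,HHR}.

\subsection{The weight filtration}
If $M$ is a connective Borel $R$-module with homotopy in even degrees, we filter it by $F^wM=\tau_{\geq2w}M$. For $R$ itself this is the Borel form of the slice filtration, and it gives a filtered commutative ring $\bR$. Each such $M$ gives a filtered $\bR$-module. We will form cofibers and smash products in filtered $\bR$-modules, as is done non-equivariantly in \cite{GIKR}. In all of the resulting objects, $F^w$ is $2w$-connective.

Call a graded Borel spectrum \emph{diagonal} if its weight $w$ part has homotopy only in degree $2w$. The diagonal objects are the heart of a $t$-structure compatible with the smash product. Hence commutative rings, modules and module maps among diagonal objects are determined by their underlying homotopy groups with the $C_2$-action. We use the same symbol for a diagonal object and for its homotopy, so that $\gr\bR=R_\ast$.

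A filtered $\bR$-module $\bN$ has a Tate spectral sequence
\[
E_1^{w,n}=\pi_n(\gr^w\bN)^t,\qquad d_r\colon E_r^{w,n}\to E_r^{w+r,n-1}.
\]
For $\bR$, our $d_r$ is the usual $d_{2r+1}$. The $E_1$-term is a module over $\pi_\ast H\Z_{(2)}^t=\F_2[u^{\pm1}]$, where $u$ is the orientation class $u_{2\sigma}$ and has bidegree $(0,2)$. If $x\in R_\ast$ has weight $w$, then $\bar x$ lifts uniquely to $F^w\bR$. It therefore acts on the whole spectral sequence, with bidegree $(w,w)$.

We need two facts about $R$, due to Araki and to Hu and Kriz; see \cite{HK} and \cite[\S\S5, 9]{HHR}.

\begin{theorem}\label{thm:Real}
\mbox{}
\begin{enumerate}
\item The ring $R^t$ is an algebra over $\Phi^{C_2}R\simeq MO$, and each $\bar v_j$ maps to zero in $\pi_\ast MO$.
\item The Tate spectral sequence of $\bR$ has $E_1=\F_2[\bar x_1,\bar x_2,\dots][u^{\pm1}]$. Its differentials are generated multiplicatively by
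\[
d_{2^j-1}(u^{2^{j-1}})=\bar v_j,\qquad j\geq1.
\]
\end{enumerate}
\end{theorem}

\subsection{A bounded quotient}
Fix $l\geq2$, and let
\[
P=2^l,\qquad \omega=\sum_{j=1}^l(2^j-1)=2P-l-2.
\]

\begin{definition}
For $m\geq l$, let $\bT_m$ be the smash product over $\bR$ of the cofibers of $\bar z$, as $z$ runs over the $x_i$ for which $i+1$ is not a power of $2$ and over
\[
v_1^2,\dots,v_l^2,\ v_{l+1},\dots,v_m.
\]
Let $\bQ$ be the colimit of the $\bT_m$, and let $Q=F^0\bQ$.
\end{definition}

These classes form a regular sequence, so the associated graded objects are diagonal:
\[
\gr\bQ=Q_\ast=\Z_{(2)}[v_1,\dots,v_l]/(v_1^2,\dots,v_l^2),\qquad
\gr\bT_m=Q_\ast[v_{m+1},v_{m+2},\dots].
\]
The group $Q_\ast$ is free of rank $P$, and it is concentrated in weights at most $\omega$. The reason for using $Q$ is that its Tate spectrum counts cells modulo $2P$.

\begin{proposition}\label{prop:Count}
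Let $X$ be a Moore spectrum of type $(i_0,\dots,i_k)$, and let $b_n$ be the length of $\pi_n(Q\wedge X)^t$. Then $b_n$ depends only on $l$ and the exponents, and $b_{n+2P}=b_n$. If $y^{2P}=1$, then
\[
\sum_{n=0}^{2P-1}b_ny^n=\Pi_k(y):=\prod_{j=1}^l(1+y^{2^{j+1}-1})\prod_{j=0}^k(1+y^{2w_j+1}).
\]
\end{proposition}
\begin{proof}
Let $Q_0$ be formed like $Q$, but without the cofibers of the $\bar v_j^2$. Its $E_1$-term is the quotient $\F_2[\bar v_1,\dots,\bar v_l][u^{\pm1}]$ of that of $\bR$. By Theorem~\ref{thm:Real} and induction on $j\leq l$, its $E_{2^j}$-term is the quotient $\F_2[\bar v_{j+1},\dots,\bar v_l][u^{\pm2^j}]$ of that of $\bR$. At $j=l$ this is concentrated in weight $0$, so the spectral sequence collapses. The Tate construction commutes with the Postnikov tower of a connective spectrum, so $\pi_nQ_0^t$ is $\F_2$ if $2P$ divides $n$ and is zero otherwise.

By Theorem~\ref{thm:Real}, multiplication by $\bar v_j^2$ is null on the Tate spectrum of any $R$-module $N$. Thus
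\[
(N/\bar v_j^2)^t\simeq N^t\vee\Sigma^{2^{j+1}-1}N^t,
\]
and this accounts for the first product. Since $Q^t$ is an $MO$-module, it is a wedge of suspensions of $H\F_2$. Since $X$ is finite, we have $(Q\wedge X)^t\simeq Q^t\wedge X$. Proposition~\ref{prop:Skeleta} now gives the second product.
\end{proof}

\section{The Tate Spectral Sequence for a Moore Spectrum}\label{sec:SS}

Throughout this section we suppose that there is a Moore spectrum of type $(i_0,\dots,i_h)$, and we take $l=\nu(i_h)$. By Corollary~\ref{cor:Four} and Lemma~\ref{lem:Exponents}, we have $l\geq2$ and $i_j\leq P$ for $1\leq j<h$. In particular, for $m<h$,
\begin{equation}\label{eq:Weights}
s_m+\omega\leq P(2^{m+1}-m-2)+\omega<2^{l+m+1}.
\end{equation}
We also fix $k\geq 0$ with $k+1<h$, and we set
\[
B=w_{k+1}-1<2^{l+k+1}.
\]
Our standing assumption is that the height is large:
\begin{equation}\label{eq:Large}
h>k+(l+1)B.
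\end{equation}

If $X$ is a Moore spectrum of type $(i_0,\dots,i_j)$, then $R\wedge X$ has homotopy $R_\ast/J_j$, which is even. Let $\bM(X)$ be the associated filtered $\bR$-module. For $X$ of type $(i_0,\dots,i_{h-1})$, we study
\[
\bY(X)=\bT_{k+l}\wedge_{\bR}\bM(X),
\]
and we write $E_r(X)$ for its Tate spectral sequence.

\subsection{The $E_1$-term}
For $m<h$, let
\[
A_m=\F_2[\bar v_{m+1},\bar v_{m+2},\dots]/(\bar v_j^{\,i_j}:m<j<h).
\]
Multiplication by $\bar v_h$ is injective on $A_m$.

\begin{definition}
A bigraded $A_m$-module is \emph{induced from level $m$} if it is of the form $V\otimes_{\F_2}A_m$, with $V$ concentrated in weights between $0$ and $s_m+\omega$.
\end{definition}

\begin{proposition}\label{prop:E1}
The term $E_1(X)$ is an $A_{k+l}$-module, and it is induced from level $k+l$.
\end{proposition}
\begin{proof}
Let $m=k+l$, which is less than $h$ by \eqref{eq:Large}. Write $R_\ast=R'\otimes R''$, where $R''=\Z_{(2)}[v_{m+1},v_{m+2},\dots]$ and $R'$ is polynomial on the remaining generators. Let $\tilde A=R''/(v_j^{i_j}:m<j<h)$. As modules over $R'\otimes R''$, we have
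\[
\gr\bT_m=Q_\ast\otimes R'',\qquad \gr\bM(X)=(R'/J_m)\otimes\tilde A.
\]
All of these objects are diagonal, and $R''$ and $\tilde A$ are free over $\Z_{(2)}$. These are therefore decompositions of graded Borel spectra, and we get
\[
\gr\bY(X)\simeq C\otimes\tilde A,\qquad C=Q_\ast\otimes^{\mathbb L}_{R'}R'/J_m.
\]
The Koszul resolution of $R'/J_m$ shows that $C$ lies in weights between $0$ and $s_m+\omega$.

The object $\tilde A$ is a wedge with one summand $S^{w\rho}\wedge H\Z_{(2)}$ for each nonzero monomial of weight $w$. The classes $\bar v_j$ act on the summands as they do on the monomials. There are finitely many summands in each weight, so $E_1(X)=\pi_\ast C^t\otimes_{\F_2}A_m$.
\end{proof}

Each $\bar v_j$ commutes with the differentials, so $E_r(X)$ is a spectral sequence of $A_{k+l}$-modules.

\subsection{Induced pages}
We know nothing about the differentials in $E_r(X)$ beyond this linearity. However, a map out of an induced module is determined on the generators, and the multiples of the large $\bar v_j$ vanish in the weights which those generators can reach.

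\begin{lemma}\label{lem:Induced}
Suppose that $E_r(X)$ is induced from level $m\geq k+l$, that $r\leq B$, and that $m'=m+l+1$ is less than $h$. Then $E_{r+1}(X)$ is induced from level $m'$.
\end{lemma}
\begin{proof}
Write $E_r(X)=V\otimes A_m$, and let
\[
A'=\F_2[\bar v_{m+1},\dots,\bar v_{m'}]/(\bar v_j^{\,i_j}:m<j\leq m'),\qquad V'=V\otimes A'.
\]
Then $E_r(X)=V'\otimes A_{m'}$, and $V'$ lies in weights between $0$ and $s_{m'}+\omega$.

By \eqref{eq:Weights} and the bound on $B$, the subspace $d_r(V)$ lies in weights at most
\[
s_m+\omega+B\leq2^{l+m+2}-2<2^{m'+1}-1.
\]
The product of $V'$ with the augmentation ideal of $A_{m'}$ vanishes in these weights, so $d_r(V)\subset V'$. Since $d_r$ is $A'$-linear, it preserves $V'$. Since it is $A_{m'}$-linear, we conclude that
\[
E_{r+1}(X)=H(V',d_r)\otimes A_{m'}.\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:Injective}
Multiplication by $\bar v_h$ is injective on $E_r(X)$ for $r\leq B$.
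\end{corollary}
\begin{proof}
By Proposition~\ref{prop:E1} and Lemma~\ref{lem:Induced}, the page $E_r(X)$ is induced from level $k+l+(r-1)(l+1)$. For $r\leq B$, this level is less than $h$ by \eqref{eq:Large}.
\end{proof}

\subsection{Dividing by $\bar v_h$}
Let $f\colon\Sigma^{2w_h}X'\to X''$ be the map of Proposition~\ref{prop:Skeleta}. It induces a map of spectral sequences $f_\ast\colon E_r(X')\to E_r(X'')$ of bidegree $(w_h,2w_h)$.

\begin{proposition}\label{prop:Divide}
There is an isomorphism $U\colon E_1(X')\to E_1(X'')$ of bidegree $(0,w_h)$ which commutes with $d_1,\dots,d_B$.
\end{proposition}
\begin{proof}
Both $\gr\bM(X')$ and $\gr\bM(X'')$ are the diagonal module $R_\ast/J_{h-1}$. As $w_h$ is even, the orientation class $u^{w_h/2}$ is an equivalence
\[
S^{2w_h}\wedge H\Z_{(2)}\simeq S^{w_h\rho}\wedge H\Z_{(2)}.
\]
The maps $\gr f$ and $\bar v_h^{\,i_h}u^{w_h/2}$ are maps of diagonal $R_\ast$-modules, and both induce multiplication by $v_h^{i_h}$ on homotopy. They are therefore homotopic, and they remain so after smashing over $R_\ast$ with $\gr\bT_{k+l}$. On $E_1$ we thus have
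\[
f_\ast=\bar v_h^{\,i_h}U,
\]
where $U$ is the isomorphism given by $u^{w_h/2}$.

Suppose that $U$ induces an isomorphism on $E_r$, for some $r\leq B$. The displayed formula then holds on $E_r$. Since $f_\ast$ and $\bar v_h$ commute with $d_r$, we have
\[
\bar v_h^{\,i_h}(Ud_r-d_rU)=0.
\]
Corollary~\ref{cor:Injective} shows that $U$ commutes with $d_r$, and so it induces an isomorphism on $E_{r+1}$.
\end{proof}

Let $c_n(X)$ be the length of $\pi_n\big(F^0\bY(X)/F^{B+1}\bY(X)\big)^t$.

\begin{corollary}\label{cor:Periodic}
For all $n$, we have $c_n(X')=c_{n+w_h}(X'')$.
\end{corollary}
\begin{proof}
The filtration on the quotient is finite. In weight $w\leq B$, its $E_\infty$-term consists of the classes in $E_1(X)$ on which $d_1,\dots,d_{B-w}$ vanish, modulo the boundaries of $d_1,\dots,d_w$. Both subgroups are preserved by $U$.
\end{proof}

\section{Counting Cells and Proving the Main Theorem}

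We keep the notation of \S\ref{sec:SS}, and we let $b_n$ be the numbers attached to $(i_0,\dots,i_k)$ by Proposition~\ref{prop:Count}.

\subsection{The truncation error}
In weights up to $B$, the object $\bY(X)$ sees only the skeleton $X_k$, and it sees almost all of $Q\wedge X_k$.

\begin{proposition}\label{prop:Error}
If $X$ is a Moore spectrum of type $(i_0,\dots,i_{h-1})$, then $|c_n(X)-b_n|\leq\epsilon$ for all $n$, where
\[
\epsilon=\begin{cases}
0&\text{if }w_{k+1}-s_k>\omega,\\
2^{2l+1}&\text{otherwise.}
\end{cases}
\]
\end{proposition}
\begin{proof}
Let $\bZ=\bQ\wedge_{\bR}\bM(X_k)$, so that $F^0\bZ=Q\wedge X_k$. We have maps
\[
\bY(X)\leftarrow\bT_{k+l}\wedge_{\bR}\bM(X_k)\to\bZ.
\]
The first is an equivalence on $\gr^w$ for $w<w_{k+1}$, and the second for $w<2^{k+l+1}-1$. Both ranges include all $w\leq B$. Hence there is a cofiber sequence
\[
F^{B+1}\bZ\to Q\wedge X_k\to F^0\bY(X)/F^{B+1}\bY(X),
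\]
and it is enough to show that each homotopy group of $(F^{B+1}\bZ)^t$ has length at most $\epsilon$.

By the Koszul resolution of $R_\ast/J_k$, the object $\gr\bZ$ is an iterated extension of suspensions of $H\Z_{(2)}$, each with the trivial or the sign action. There is one for each pair $(S,\mu)$, where $S\subset\{0,\dots,k\}$ and $\mu$ is one of the $2^l$ monomials in $Q_\ast$. It has weight $w_S+|\mu|$, where $|\mu|\leq\omega$ is the weight of $\mu$. In particular $\gr\bZ$ is bounded in weight. Since $F^w\bZ$ is $2w$-connective, the filtration is finite.

Each pair contributes at most $1$ to the length of each Tate homotopy group, so we count the pairs of weight greater than $B$. If $w_{k+1}-s_k>\omega$, then $s_k+\omega\leq B$, and there are none. In general $B\geq s_k$, so such a pair has $s_k-w_S<\omega$. For $j>l$ we have $w_j\geq2^{l+1}-1>\omega$, and hence $S$ contains every $j$ with $l<j\leq k$. This leaves at most $2^{l+1}$ choices for $S$ and $2^l$ choices for $\mu$.
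\end{proof}

Let $\zeta=\exp(\pi\sqrt{-1}/P)$, a primitive $2P$th root of unity.

\begin{corollary}\label{cor:Upper}
If \eqref{eq:Large} holds, then $|\Pi_k(\zeta)|\leq2P\epsilon$.
\end{corollary}
\begin{proof}
The number $w_h=i_h(2^h-1)$ is an odd multiple of $P$, so $b_{n+w_h}=b_{n+P}$. Corollary~\ref{cor:Periodic} and Proposition~\ref{prop:Error}, applied to both $X'$ and $X''$, give $|b_n-b_{n+P}|\leq2\epsilon$. Since $\zeta^P=-1$, we have
\[
\Pi_k(\zeta)=\sum_{n=0}^{P-1}(b_n-b_{n+P})\zeta^n.\qedhere
\]
\end{proof}

\subsection{A product of roots of unity}
The opposite inequality is elementary, and it does not use \eqref{eq:Large}.

\begin{lemma}\label{lem:Lower}
The number $\Pi_k(\zeta)$ is never zero. If $k=9l+2$ and $i_k\leq P/4$, then $|\Pi_k(\zeta)|>2^{3l+2}$.
\end{lemma}
\begin{proof}
Each of the $l+k+1$ factors has the form $1+\zeta^n$ with $n$ odd, and so
\[
|1+\zeta^n|=2\,|\cos(\pi n/2P)|\geq2\sin(\pi/2P)\geq2/P.
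\]
This gives the first claim.

Call $n$ \emph{good} if it is congruent modulo $2P$ to an integer of absolute value at most $P/2$. In this case $|1+\zeta^n|\geq\sqrt2$. We show that if $i_k\leq P/4$, then all but at most two of the exponents are good.

The exponents $2^{j+1}-1$ with $1\leq j\leq l$ are good unless $j=l-1$, and the exponent $2w_0+1=1$ is good. For $1\leq j\leq k$, we have
\[
2w_j+1=2^{j+1}i_j-2i_j+1.
\]
If $j+\nu(i_j)\geq l$, then this is congruent to $1-2i_j$, and it is good because $i_j\leq i_k\leq P/4$. If this inequality fails for some $j$, let $j_0$ be the largest one. For $1\leq j<j_0$, Lemma~\ref{lem:Exponents} gives $i_j\leq2^{\nu(i_{j_0})}$, and hence
\[
0<2w_j+1<2^{j+1}i_j\leq2^{j_0+\nu(i_{j_0})}\leq P/2.
\]
Thus only $j=j_0$ can fail to be good. For $k=9l+2$ we conclude that
\[
|\Pi_k(\zeta)|\geq(2/P)^2\cdot2^{(l+k-1)/2}=2^{3l+5/2}.\qedhere
\]
\end{proof}

\subsection{Proof of Main Theorem}

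\begin{maintheorem}
If there is a Moore spectrum of type $(i_0,\dots,i_h)$ with $h\geq1$, and $l=\nu(i_h)$, then $h<2^{11(l+1)}$.
\end{maintheorem}
\begin{proof}
Suppose that $h\geq2^{11(l+1)}$, and let $K=9l+2$. Choose
\[
k=\begin{cases}
K&\text{if }i_K\leq P/4,\\
K+7&\text{if }i_K>P/4.
\end{cases}
\]
In both cases $k\leq9l+9$, so $k+1<h$ and $B<2^{10l+10}$. Since $l+1\leq2^l$, we have
\[
k+(l+1)B\leq9l+9+2^{11l+10}<h.
\]
Thus \eqref{eq:Large} holds, and Corollary~\ref{cor:Upper} applies.

In the first case, it gives $|\Pi_k(\zeta)|\leq2P\cdot2^{2l+1}=2^{3l+2}$. This contradicts Lemma~\ref{lem:Lower}.

In the second case, Lemma~\ref{lem:Exponents} gives
\[
w_{k+1}-s_k>i_K+\dots+i_{K+7}>2P>\omega.
\]
Hence $\epsilon=0$ and $\Pi_k(\zeta)=0$, which again contradicts Lemma~\ref{lem:Lower}.
\end{proof}

Since $i_h\geq2^{\nu(i_h)}$, a Moore spectrum with $i_h\leq N$ has $h<(2N)^{11}$. This proves Theorem~\ref{thm:Unbounded}.

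\section{Conjectures and odd primes}\label{sec:Conjectures}

Nothing in this section is proved. We have not tried to optimize the constant $11$, since we do not believe that a polynomial bound is the right one.

The obstruction we found is the differential $d_{2^l-1}(u^{2^{l-1}})=\bar v_l$. In the Lubin--Tate theory $E_h$, Hahn and Shi show that this differential is nonzero for every $l\leq h$, which gives $E_h^{hC_2}$ its period of $2^{h+2}$ \cite{HahnShi}. If the cells of a Moore spectrum never interfered with it, we would have the following.

\begin{conjecture}
If there is a Moore spectrum of type $(i_0,\dots,i_h)$ with $h\geq1$, then $2^{h+1}$ divides $i_h$.
\end{conjecture}

For $h=1$ this is Corollary~\ref{cor:Four}, and for $h=2$ it is consistent with \cite{BHHM}. The serious loss in our argument is in Lemma~\ref{lem:Induced}, where every page costs $l+1$ generators. In the spectral sequence for $\bR$ itself, the generator $\bar v_j$ is not affected until page $2^j-1$. Larger groups should also play a part. Their fixed points have longer periods \cite{Periodicity}, and at height $2$ the period $64$ for the quaternion group matches the exponent $32$.

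At an odd prime $p$, Nave's theorem suggests the same behavior.

\begin{conjecture}
At every prime, the $p$-adic valuation of the top exponent of a generalized Moore spectrum tends to infinity with the height.
\end{conjecture}

Our proof does not carry over. It uses that every formal group has an automorphism of order $2$, which is what makes all of the large $\bar v_j$ act freely in Proposition~\ref{prop:E1}. An automorphism of order $p$ exists only at finite heights divisible by $p-1$.

\end{document}
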